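\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\sub}[1]{\medskip\noindent{\bf #1.}\ }
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CC}{\mathbf C}\newcommand{\QQ}{\mathbf Q}\newcommand{\ZZ}{\mathbf Z}
\newcommand{\HH}{\mathbf H}\newcommand{\WW}{\mathbf W}
\newcommand{\dW}{\dot W}\newcommand{\dH}{\dot H}\newcommand{\dJ}{\dot J}
\newcommand{\dC}{\dot C}\newcommand{\dR}{\dot R}\newcommand{\dA}{\dot A}
\newcommand{\dt}{\dot t}\newcommand{\dE}{\dot E}
\newcommand{\ci}{\mathcal I}\newcommand{\dci}{\dot{\mathcal I}}
\newcommand{\ce}{\mathcal E}\newcommand{\cf}{\mathcal F}\newcommand{\cg}{\mathcal G}
\newcommand{\ch}{\mathcal H}\newcommand{\cl}{\mathcal L}
\newcommand{\s}{\sigma}\newcommand{\g}{\gamma}\newcommand{\la}{\lambda}
\newcommand{\D}{\Delta}\newcommand{\e}{\epsilon}\newcommand{\Om}{\Omega}
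\newcommand{\inv}{^{-1}}

\title[Deligne--Lusztig characters of disconnected groups]
{Multiplicities in the Deligne--Lusztig characters of disconnected reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over $F_q$ with Frobenius map $F$, and let $\s$ be an
automorphism of $G$ of finite order which commutes with $F$. Digne and Michel \cite{DM} and Malle
\cite{Ma1} extended the characters of \cite{DL1} to the coset $G^F\s$ of
$G^F\rtimes\langle\s\rangle$. When $\s=1$ and the centre is connected, these characters are
decomposed by Lusztig's theorem \cite[4.23]{L1}. That theorem has two parts: each almost character
is supported on one family, and its coefficients are entries of a nonabelian Fourier matrix.
In \cite[2.4]{L4} Lusztig obtained a formula for intersection cohomology on the coset, and deduced
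the first part for the unipotent characters of $G^F\s$, as Malle had conjectured.

In this paper we prove that formula, and both parts of the theorem, for the Deligne--Lusztig
characters of $G^F\s$ in every Lusztig series and for every $q$ (Theorem 2.3). As in \cite{L1}, the
centre is assumed connected. The exact multiplicities require a further condition, 2.2$(*)$. It
holds whenever $\s$ normalizes each simple factor of $G$, and without it the formula can be false
(see 3.9). The first part needs neither assumption: it holds on any rational component of any
reductive group (Corollary 2.4).

Multiplicities on a coset were known in several cases. Unipotent characters were treated in type
$A$ in \cite{DM,Bo,Ca} and in small rank in \cite{Ma1}. Waldspurger \cite{W1,W2} and Shu \cite{Sh}
treated orthogonal groups and twisted general linear groups, with restrictions on $q$ or on the
characteristic. A formula for unipotent characters of even orthogonal groups was announced in
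\cite[2.21]{L4}; it is a special case of 3.8(b). More recently, Jordan decompositions for
disconnected groups were constructed by Solleveld \cite{So}, using Lusztig--Yun \cite{LY}, and by
Mishra \cite{Mi}, using \cite{AM}. These parametrize the irreducible representations. To our
knowledge they do not compute the multiplicities on a coset, and we do not use them.

Section 2 follows the method of \cite[Ch.~2, 3]{L1} and \cite{L4}: Shintani descent, a finiteness
argument and duality. The additional step is to show that, with a local system present, $\s$ still
leads to a Hecke algebra with positive weights. Section 3 starts from the modules attached to cells
in \cite[Ch.~6]{L1} and \cite[2.20]{L4}. The trace of $\s$ on a multiplicity space is bounded by
the dimension of that space, which is known. We show that the orthogonality relations force
equality often enough to determine all the traces.

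\medskip
{\it Notation.} Varieties are over an algebraic closure of $F_q$, of characteristic $p$. We identify
$\bar\QQ_\ell$ with $\CC$, for a prime $\ell\ne p$. The cohomology sheaves of a complex $K$ are
$\ch^iK$, with stalks $\ch^i_xK$. The complex $IC(Y,\cl)$ restricts to $\cl$ in degree $0$. A
superscript denotes fixed points, and $v$ is an indeterminate.

\section*{1. Preliminaries}

\sub{1.1} A {\it datum} is a triple $(W,\g,\s)$, where $W$ is the Weyl group of a based root system
and $\g,\s$ are commuting automorphisms of that based root system. Let $l$ be the length function
and $w_0$ the longest element. The group $\dW=W^\s$ is a Weyl group with weight function $l$. Its
simple reflections are the longest elements attached to the $\s$-orbits of simple roots.

Let $\dH$ be its Hecke algebra over $\ZZ[v,v\inv]$, with basis $(T_y)$ and relations
$(T_s-v^{l(s)})(T_s+v^{-l(s)})=0$. Let $\dC_y=\sum_xp_{x,y}T_x$ be the bar-invariant element with
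$p_{y,y}=1$ and $p_{x,y}\in v\inv\ZZ[v\inv]$ for $x\ne y$. Let $\dJ$ be the asymptotic ring, with
basis $(\dt_y)$; see \cite[\S5, \S18]{L3}. {\it Dots are omitted for the datum $(W,\g,1)$.} We write
$\preceq$ for the two-sided preorder on $W$. It is reversed by $y\mapsto yw_0$.

We use the following facts from \cite[\S16, 23.5]{L3}; see also \cite[2.16, 2.18]{L4}.

(a) {\it Properties P1--P15 of \cite{L3} hold for $(\dW,l)$. The $a$-function and the distinguished
involutions of $\dW$ come from those of $W$ by restriction. The left (resp.\ two-sided) cells of
$\dW$ are the nonempty intersections of $\dW$ with those of $W$. The two-sided preorder of $\dW$
implies $\preceq$.}

(b) {\it Each structure constant of $\dJ$ is the trace of an operator of finite order on a space
whose dimension is the corresponding structure constant of $J$.}

\sub{1.2} Let $\psi:\dH\to\dJ[v,v\inv]$ be the homomorphism of \cite[18.9]{L3}, composed with the
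involution $T_s\mapsto-T_s\inv$ of $\dH$. At $v=1$ it turns a simple $\QQ\dW$-module $E$ into a
$\dJ$-module $E_\infty$. (In the notation of \cite{L3,L4} this is $(E\otimes\sgn)_\spadesuit$.)
Pulling back by $\psi$ gives a simple module $E_v$ over $\QQ(v)\otimes\dH$. For $Q>1$ it also gives
a simple module $E_Q$ over the complex specialization $\dH_Q$ at $v=Q^{1/2}$.

There is a unique two-sided cell $c_E$ of $W$ containing all $y\in\dW$ with $\dt_yE_\infty\ne0$. We
have $c_{E\otimes\sgn}=c_Ew_0$. The formula defining $\psi$ shows:

(a) {\it If $\dC_yE_v\ne0$ then $c_E\preceq y$. If $y\in c_E$ then $\dC_y$ acts on $E_v$ as
$\pm\dt_yv^{a(y)}$ plus lower powers of $v$. The sign depends only on $y$.}

Let $\dci$ be the set of $\g$-stable $E$, up to isomorphism. For each of them choose a rational
operator $\D$ of finite order with $\D y\D\inv=\g(y)$; it is unique up to sign \cite[3.2]{L1}. We
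take $\D=1$ if $\g$ is trivial on $\dW$. The operator $\D$ also acts on $E_\infty,E_v,E_Q$.

For a two-sided cell $c$ of $W$ put $\dot c=c\cap\dW$ and $\dci_c=\{E\in\dci;c_E=c\}$. Let
$\CC\dci_c$ be the Hermitian space with orthonormal basis $\dci_c$. For $y\in\dot c$ set
$$\dA_y=\sum_{E\in\dci_c}\tr(\dt_y\D,E_\infty)E.$$
These vectors have integer coordinates. They span $\CC\dci_c$, since $\QQ\otimes\dJ$ is split
semisimple.

\sub{1.3} Let $d\in\dW$ be a distinguished involution, with left cell $\Gamma\subset W$. Put
$\Om_d=\Gamma\cap\Gamma\inv$ and $\dot\Om_d=\Om_d^\s$. The $\dt_y$ with $y\in\dot\Om_d$ form a basis
of a ring with unit $\pm\dt_d$. Its simple modules over $\QQ$ are the nonzero spaces
$\dt_dE_\infty$. The left cell module of $\dW$ attached to $d$ is
$[d]_\s=\sum_E\dim(\dt_dE_\infty)E$, and we write $[d]$ for that of $W$. There are positive integers
$f_E$ such that
\begin{equation}
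\sum_{y\in\dot\Om_d}\tr(\dt_y,E_\infty)\tr(\dt_y,E'_\infty)
=\delta_{E,E'}f_E\dim(\dt_dE_\infty).\tag{a}
\end{equation}
Any two left cells in a two-sided cell are joined by a chain in which consecutive modules share a
constituent. For these facts see \cite[\S\S18--21]{L3}.

\sub{1.4} Let $G$ be connected reductive with connected centre, and let $F$ be the Frobenius map of
an $F_q$-structure. Fix an $F$-stable pinning, with Borel subgroup $B=TU$. Let $\WW$ be the Weyl
group of $G$, with length $|w|$ and Tits representatives $n_w$. We have $F(n_w)=n_{\delta(w)}$ for an
automorphism $\delta$ of $\WW$.

For a Kummer local system $\nu$ on $T$ put $w\nu=(w\inv)^*\nu$. Let $\Phi_\nu$ be the set of roots
on whose coroot $\nu$ is trivial. As the centre is connected, the stabilizer of $\nu$ is the Weyl
group of $\Phi_\nu$. Let $l_\nu(w)$ be the number of positive roots of $\Phi_\nu$ made negative by
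$w$.

Fix Kummer local systems $\la,\mu$ in the same $\WW$-orbit with $F^*\mu=\la$. Let $W$ be the
stabilizer of $\la$; its length function is $l=l_\la$. Let $w_1$ be the unique element with
$w_1\mu=\la$ and $l_\mu(w_1)=0$. For $y\in W$ put $\g(y)=w_1\delta(y)w_1\inv$.

Let $w\in Ww_1$ and $G_w=Bn_wB$. Let $\cl_w$ be the inverse image of $\la$ under the map
$G_w\to T$, $utn_wu'\mapsto t$, and let $K_w=IC(\bar G_w,\cl_w)$. By equivariance,
$\ch^iK_w|_{G_x}$ is a sum of copies of $\cl_x$ if $x\in Ww_1$, and is zero otherwise. The inverse
image of $\cl_w$ under $g\mapsto g\inv F(g)$ descends to a local system $\cf_w$ on
$X_w=\{gB;\,g\inv F(g)\in G_w\}$. That of $K_w$ descends to $IC(\bar X_w,\cf_w)$. For $y\in W$ we
obtain $G^F$-modules
$$\HH^i(y)=H^i(\bar X_{yw_1},IC(\bar X_{yw_1},\cf_{yw_1})).$$
The following is contained in \cite[1.24, 2.20, 3.8]{L1}.

(a) {\it If $r$ is sufficiently divisible, all eigenvalues of $F^r$ on $\ch^i_{n_x}K_w$ and on
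$\HH^i(y)$ are equal to $q^{ri/2}$.}

The constituents of the $\HH^i(y)$ form a Lusztig series $\ce_\la$. Put
$$R_y=\sum_i(-1)^iH^i_c(X_{yw_1},\cf_{yw_1}),\qquad
R_E=|W|\inv\sum_{y\in W}\tr(y\D,E)R_y\quad(E\in\ci).$$

\sub{1.5} Let $c$ be a $\g$-stable two-sided cell of $W$. Choose one irreducible component of $W$ in
each $\g$-orbit. Let $\cg_c$ be the product of the finite groups attached in \cite[Ch.~4]{L1} to the
corresponding factors of $c$. Let $M_c=M(\cg_c)$, with its Fourier pairing $\{\,,\}$ and its
imbedding $\ci_c\to M_c$, $E\mapsto x_E$. The functions $\hat z=\{\cdot,z\}$ form an orthonormal
basis of $\CC^{M_c}$. The element $(1,1)$ is one of the $x_E$, and $\widehat{(1,1)}$ vanishes
nowhere. If $\cg_c=(\ZZ/2)^n$ then $M_c$ is a symplectic $F_2$-space of dimension $2n$ with origin
$(1,1)$, and $\{x,z\}=2^{-n}(-1)^{(x,z)}$.

We can now state \cite[4.23]{L1}. The twisted pairings which occur there become $\{\,,\}$, up to
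signs of rows and columns, once a base point is chosen.

\begin{claim}{Theorem 1.6 (Lusztig)} The set $\ce_\la$ is a disjoint union of families $\ce_c$,
indexed by the $\g$-stable two-sided cells. There are bijections $\ce_c\to M_c$,
$\rho\mapsto x_\rho$, and signs $\e_\rho,\e_E$ such that
$$R_E=\e_E\sum_{\rho\in\ce_c}\e_\rho\{x_\rho,x_E\}\rho\qquad(E\in\ci_c).$$
\end{claim}

Here $x_E$ and $\e_E$ depend only on $(W,\g)$ and $\D$, and $\e_E=1$ if $\g=1$. They are compatible
with products. They are also compatible with replacing a $\g$-orbit of $k$ components by one
component equipped with $\g^k$; see \cite[4.20, 4.21]{L1}.

\section*{2. The main results}

\sub{2.1} We keep the setting of 1.4. Let $\s$ be an automorphism of $G$ of finite order which
commutes with $F$ and preserves the pinning. Fix an even $m$ with $\s^m=1$, and let
$\hat G=G\rtimes\ZZ/m$, with $\s$ as generator of $\ZZ/m$. Assume that $\s^*\la=\la$. Then $\s$ fixes
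$\mu$ and $w_1$, and $(W,\g,\s)$ is a datum.

For functions on $G^F\s$ put
$\langle f,f'\rangle=|G^F|\inv\sum_{g\in G^F}f(g\s)\overline{f'(g\s)}$. A virtual $\hat G^F$-module
will be identified with its character on $G^F\s$. Choose an extension $\tilde\rho$ to $\hat G^F$ of
each $\s$-stable irreducible $G^F$-module $\rho$. The $\tilde\rho$ form an orthonormal basis of the
class functions on $G^F\s$. Changing the extension multiplies $\tilde\rho$ by an arbitrary $m$-th
root of $1$.

Let $y\in\dW$ and $w=yw_1$. We let $\s$ act on $\cl_w$ so that it is trivial on the stalk at $n_w$.
Then $\hat G^F$ acts on $\HH^i(y)$ and on $H^i_c(X_w,\cf_w)$. Put
$$\dR_y=\sum_i(-1)^iH^i_c(X_w,\cf_w),\qquad
\dR_E=|\dW|\inv\sum_{y\in\dW}\tr(y\D,E)\dR_y\quad(E\in\dci).$$
As $\la$ and $y$ vary, the $\dR_y$ give all the Deligne--Lusztig characters of the coset, up to
roots of $1$. The assumption that $\s$ is pinned loses nothing. Both points are explained in 2.11.

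\sub{2.2} Consider the condition

$(*)$ {\it $\s$ maps each irreducible component of $\Phi_\la$ which is not of type $A$ to itself.}

It holds for every $\la$ if $\s$ normalizes each simple factor of $G$. To see this we may assume that
the root system of $G$ is irreducible and that $\s$ acts nontrivially on it. In type $A$ all
subsystems have components of type $A$. In types $D_4$ and $E_6$ there is no room for two components
of rank at least $4$. In the remaining cases of type $D$, $\s$ is a reflection. A component
orthogonal to its image under a reflection has rank one.

The case $\la=1$ of (i) and (ii) below is \cite[2.4]{L4}.

\begin{claim}{Theorem 2.3} {\rm(i)} The $\dR_E$ $(E\in\dci)$ are orthonormal, and for $y\in\dW$ we
have
$$\sum_i(-1)^i\HH^i(y)v^{i-|yw_1|}=\sum_{E\in\dci}\tr(\dC_y\D,E_v)\dR_E.$$

{\rm(ii)} If $E\in\dci_c$ then $\dR_E$ is a linear combination of extensions of members of $\ce_c$.

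{\rm(iii)} Assume $(*)$, and let $\dci_c\ne\emptyset$. There are an injective map
$\iota:\dci_c\to M_c$ and signs $\dot\e_E$, depending only on the datum and the operators $\D$, with
the following property. Every $\rho\in\ce_c$ is $\s$-stable, and there is a unique choice of the
extensions $\tilde\rho$ for which
$$\dR_E=\dot\e_E\sum_{\rho\in\ce_c}\{x_\rho,\iota(E)\}\tilde\rho
\qquad\text{for all }E\in\dci_c.$$
\end{claim}

We prove (i) in 2.9, (ii) in 2.10 and (iii) in 3.1--3.6. The map $\iota$ and the signs are
constructed in the course of the proof; see also 3.7 and 3.8.

By (iii), for $\rho\in\ce_c$ and $y\in\dW$ we have
$$\langle\dR_y,\tilde\rho\rangle=\sum_{E\in\dci_c}\dot\e_E\tr(y\D,E)\{x_\rho,\iota(E)\}.$$
If $\dci_c=\emptyset$, the multiplicity is zero by (ii). So, under $(*)$, the multiplicities on
$G^F\s$ agree with the unipotent multiplicities of the adjoint group with datum $(W,\g,\s)$.

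A function on a coset is called {\it uniform} if it is a linear combination of Deligne--Lusztig
characters. When the centre is disconnected, a {\it family} means the set of constituents of the
restriction of a family under a regular imbedding.

\begin{claim}{Corollary 2.4} Let $D$ be an $F$-stable component of an arbitrary reductive group over
$F_q$, with identity component $G$. Let $\ce$ be a family of $G^F$. Then orthogonal projection onto
the span of the extensions of the $D^F$-stable members of $\ce$ takes uniform functions on $D^F$ to
uniform functions.
\end{claim}

The proof is in 2.11. It also shows that every Deligne--Lusztig character of $D^F$ is, up to a root
of $1$, the restriction of some $\dR_y$.

\sub{2.5} Let $r$ be sufficiently divisible, and put $Q=q^r$, $F_r=F^r\s$, $G_r=G^{F_r}$. In
particular we assume that $r$ is even, that $F^r$ is split and that 1.4(a) holds for $\la^{\pm1}$. We
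also assume that $Q-1$ is divisible by the order of $\la$, and by four times that order if $p\ne2$.
We identify a function $f$ on $G_r$ with $|B^{F_r}|\inv\sum_gf(g)g\in\CC[G_r]$.

Each $\nu\in\WW^\s\la$ defines a character $\theta_\nu$ of $T^{F_r}$, hence of $B^{F_r}$. For
$w\in\WW^\s$ let $T_{w,\nu}$ be the function supported on $G_w^{F_r}$ such that
$$T_{w,\nu}(un_wb)=Q^{-|w|/2}\theta_\nu(b)\qquad(u\in U^{F_r},\ b\in B^{F_r}).$$
We have $T_{x,y\nu}T_{y,\nu}=T_{xy,\nu}$ if $|xy|=|x|+|y|$. The algebra spanned by these functions is
of the kind studied in \cite{HL}. We need its exact signs. Let $s$ be a simple reflection of
$\WW^\s$ and let $L=l_\nu(s)$. We show that $L>0$ implies $s\nu=\nu$, and that
\begin{equation}
T_{s,s\nu}T_{s,\nu}=T_{1,\nu}+(Q^{L/2}-Q^{-L/2})T_{s,\nu}.\tag{a}
\end{equation}

Let $U_s\subset U$ be generated by the root subgroups made negative by $s$. For
$u\in U_s^{F_r}-\{1\}$ define $h(u)\in T$ by $n_s\inv un_s\in Un_sh(u)U$. Evaluating at $1$ and at
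$n_s$, we find that the left side of (a) is
$$\theta_\nu(n_s^{-2})T_{1,\nu}+Q^{-|s|/2}\Sigma\,T_{s,\nu},\qquad
\Sigma=\sum_{u\ne1}\theta_\nu(h(u)).$$
The orbit defining $s$ has type $A_1^k$ or $A_2^k$. Put $Q'=Q^k$. We may compute in $SL_2(Q')$ or in
$SU_3(Q')$. There $\theta_\nu$ becomes a character $\theta$ of $F_{Q'}^*$ or of $F_{Q'^2}^*$. Our
assumption on $Q$ gives $\theta(-1)=1$, so $\theta_\nu(n_s^2)=1$.

In $SL_2$ we have $\Sigma=\sum_{b\ne0}\theta(b)$. This is $Q'-1$ if $\theta=1$, in which case $L=k$.
Otherwise $\Sigma=0$ and $L=0$.

In $SU_3$ the element $u$ has entries $u_{12}=a$, $u_{23}=\bar a$, $u_{13}=b$, where
$\bar a=a^{Q'}$ and $b+\bar b=a\bar a$. The first entry of $h(u)$ is $\pm b$. Counting the $a$ for
each $b$ gives
$$\Sigma=(Q'+1)\sum_{b\ne0}\theta(b)-Q'\sum_{b\ne0,\ b+\bar b=0}\theta(b).$$
There are three cases.
\begin{itemize}
\item If $\theta=1$, then $L=3k$ and $\Sigma=Q'^3-1$.
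\item If $\theta$ is nontrivial on $F_{Q'}^*$, then $L=0$ and $\Sigma=0$.
\item Otherwise, of the positive roots of each $A_2$, only the highest lies in $\Phi_\nu$. Thus
$L=k$. Since $\nu$ is $\s$-fixed, it has order $2$ on the simple coroots, so $\theta$ is the
quadratic character. For $b+\bar b=0$ we get $\theta(b)=(-1)^{(Q'+1)/2}=-1$. Hence
$\Sigma=Q'(Q'-1)$.
\end{itemize}
This proves (a). Whenever $L>0$, the element $s$ is a product of reflections in roots of $\Phi_\nu$,
so it fixes $\nu$.

\sub{2.6} For $x,y\in\WW^\s$ we have $l_\nu(xy)\le l_{y\nu}(x)+l_\nu(y)$, with equality if
$|xy|=|x|+|y|$. We show:

(a) {\it If $l_\nu(xy)=l_{y\nu}(x)+l_\nu(y)$ then $T_{x,y\nu}T_{y,\nu}=T_{xy,\nu}$.}

By induction on $|x|$ we may assume that $x=s$ is simple and that $|sy|<|y|$. Then
$l_\nu(y)=l_{y\nu}(s)+l_\nu(sy)$, so $l_{y\nu}(s)=0$. Now write $T_{y,\nu}=T_{s,sy\nu}T_{sy,\nu}$ and
apply 2.5(a).

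(b) {\it Each simple reflection $t$ of $\dW$ has the form $z\inv sz$, where $s$ is a simple
reflection of $\WW^\s$, $z\in\WW^\s$ and $l_\la(z)=0$.}

Take a reduced expression of $t$ in $\WW^\s$. Let $sz$ be its shortest right factor with
$l_\la(sz)>0$. By 2.5, $s$ fixes $z\la$, so $t'=z\inv sz$ lies in $\dW-\{1\}$. The inversions of $t'$
in $\Phi_\la$ are those of $sz$, and so are among those of $t$. Hence $t'$ lies in the parabolic
subgroup of $W$ with longest element $t$. The only $\s$-fixed elements of that subgroup are $1$ and
$t$. This proves (b).

(c) {\it Let $e=T_{1,\la}$. Then $T_y\mapsto T_{y,\la}$ is an algebra isomorphism
$\dH_Q\to e\CC[G_r]e$. Moreover $T_{yw_1,\mu}=T_{y,\la}T_{w_1,\mu}$.}

The $T_{y,\la}$ $(y\in\dW)$ form a basis of $e\CC[G_r]e$. The braid relations and the last formula
follow from (a). By (a) and (b), $T_{t,\la}$ is conjugate to $T_{s,z\la}$, and $l(t)=l_{z\la}(s)$. So
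the quadratic relations follow from 2.5(a). We use (c) as an identification.

The next result extends \cite[2.7]{L4}, which is the case $\la=1$, and the formula of
\cite[1.24]{L1}, which is the case $\s=1$.

\begin{claim}{Proposition 2.7} For $x,y\in\dW$ we have
$$p_{x,y}=\sum_i(-1)^i\tr(\s^*,\ch^i_{n_{xw_1}}K_{yw_1})\,v^{i+|xw_1|-|yw_1|}.$$
The trace function of $F_r$ on $K_{yw_1}$ is $Q^{|yw_1|/2}\dC_yT_{w_1,\mu}$.
\end{claim}

Call the sum $\pi_{x,y}$, and put $h_y=\sum_x\pi_{x,y}T_x$. We have $\pi_{y,y}=1$. The support
condition gives $\pi_{x,y}\in v\inv\CC[v\inv]$ for $x\ne y$. Write $\chi$ for the trace function of
$F_r$. By 1.4(a) and 2.6(c),
\begin{equation}
\chi(K_{yw_1})=Q^{|yw_1|/2}h_yT_{w_1,\mu}.\tag{a}
\end{equation}
It remains to show that $h_y=\dC_y$.

Let $w=xw_1$ and let $j_w:G_w\to G$ be the inclusion. The convolution of $Rj_{w*}\cl_w$ with the
standard object attached to $w\inv$ is supported on $B$. This is the invertibility of standard
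objects; see \cite[\S3]{LY}. Thus $\chi(Rj_{w*}\cl_w)T_{w\inv,\la}$ is a multiple of $e$. Using
2.6(a), and comparing values at $n_w$ to find the constant, we get
\begin{equation}
\chi(Rj_{w*}\cl_w)=Q^{|w|/2}T_{x\inv}\inv T_{w_1,\mu}.\tag{b}
\end{equation}

In the Grothendieck group of Weil complexes, write $K_{yw_1}$ as the sum of the extensions by zero
of its restrictions to the $\s$-orbits of Bruhat cells. Apply Verdier duality. An orbit with more
than one cell contributes nothing to $\chi$, since $F_r$ fixes none of the corresponding direct
summands. The dual of $j_{w!}\cl_w$ is $Rj_{w*}\cl_w\inv[2k](k)$, where $k=|w|+\dim B$. The dual of
$K_w$ is the analogous complex for $\la\inv$, with the same shift and twist.

Let $h'_y$ be defined like $h_y$, using $\la\inv$. Extend the bar involution antilinearly to complex
coefficients. Then (a) and (b) for $\la\inv$ give $h'_y=\overline{h_y}$ in $\dH_Q$. This holds for
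infinitely many $Q$, hence identically in $v$. So $h_y-\dC_y$ and its bar conjugate both lie in
$\sum_xv\inv\CC[v\inv]\dC_x$. This forces $h_y=\dC_y$.

\sub{2.8} Let $y\in\dW$, $g\in G^F$ and $f=\dC_yT_{w_1,\mu}$. Write $g=aF_r(a)\inv$ and put
$\hat g=a\inv F(a)\in G_r$. The solutions of $gF_r(b)=b$ in $G$ are the elements $ah$ with
$h\in G_r$. Apply the trace formula to the Frobenius map $gF_r$ of $\bar X_{yw_1}$. By 1.4(a) and 2.7
we obtain
\begin{equation}
\sum_i(-1)^iQ^{(i-|yw_1|)/2}\tr((g\s)\inv,\HH^i(y))
=|B^{F_r}|\inv\sum_{h\in G_r}f(h\inv\hat gF(h)).\tag{a}
\end{equation}

Form $G_r\rtimes\langle\phi\rangle$, where $\phi$ has infinite order and acts on $G_r$ by $F$. The
right side of (a) is the trace of $\xi\mapsto f\phi\,\xi\,(\hat g\phi)\inv$ on $\CC[G_r]$. Hence it
equals
$$\sum_V\tr(f\phi,V)\tr((\hat g\phi)\inv,V).$$
Here $V$ runs over the $F$-stable simple $G_r$-modules, each extended so that $\phi$ acts with
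finite order.

We have $\phi T_{w,\nu}\phi\inv=T_{\delta(w),\nu'}$, where $F^*\nu'=\nu$. Put
$\Theta=T_{w_1,\mu}\phi$. By 2.6(a) we have $\Theta=e\Theta e$ and $\Theta T_y=T_{\g(y)}\Theta$. For
the same reason $\Theta^k=e\phi^k$ when $k$ is sufficiently divisible.

The $V$ with $eV\ne0$ are the modules $V_E$ with $eV_E=E_Q$. By the relations just stated, $V_E$ is
$F$-stable exactly when $E\in\dci$. In that case $\Theta$ acts on $E_Q$ as $\D$ times a root of $1$.
Rescale $\phi$ on $V_E$ so that this root is $1$, and put $\xi_{E,r}(g\s)=\tr(\hat g\phi,V_E)$. The
complex conjugate of (a) is then
\begin{equation}
\sum_i(-1)^iQ^{(i-|yw_1|)/2}\HH^i(y)=\sum_{E\in\dci}\tr(\dC_y\D,E_Q)\xi_{E,r}.\tag{b}
\end{equation}
The Shintani correspondence $g\s\mapsto\hat g\phi$ is a bijection on classes and preserves the
orders of centralizers. Therefore the $\xi_{E,r}$ are orthonormal.

\sub{2.9} We now argue as in \cite[2.15]{L4}. The matrix $(\tr(\dC_y\D,E_Q))_{y,E}$ is rational of
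rank $|\dci|$. By 2.8(b), the values of $\xi_{E,r}$ thus lie in a cyclotomic field independent of
$r$. They are algebraic integers. Since $\langle\xi_{E,r},\xi_{E,r}\rangle=1$, all their conjugates
have absolute value at most $|G^F|^{1/2}$. So there are only finitely many possibilities for
$(\xi_{E,r})_E$. One of them, say $(\xi_E)_E$, occurs for infinitely many $r$. Hence the formula in
2.3(i) holds with $\xi_E$ in place of $\dR_E$.

Put $v=1$ in this formula. Stratifying $\bar X_{yw_1}$ and using 2.7, we see that the left side
becomes $\sum_xp_{x,y}(1)\dR_x$. The matrix $(p_{x,y}(1))$ is invertible, so
$\dR_x=\sum_E\tr(x\D,E)\xi_E$ for all $x\in\dW$. The orthogonality relations on $\dW\g$ now give
$\xi_E=\dR_E$. This proves 2.3(i).

\sub{2.10} Let $\rho\in\ce_c$ be $\s$-stable and let $\langle\dR_E,\tilde\rho\rangle\ne0$. We first
show:

(a) $c\preceq c_E$.

Apply 2.3(i) with $\s=1$, together with 1.6 and 1.2(a). We see that $\rho$ occurs in $\HH^i(y)$ only
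if $c\preceq y$. Let $I$ be the $\QQ(v)$-span of the $\dC_y$ with $c\not\preceq y$. By 2.3(i), the
linear form
$$h\mapsto\sum_{E'\in\dci}\langle\dR_{E'},\tilde\rho\rangle\tr(h\D,E'_v)$$
vanishes on $I$. By 1.1(a), $I$ is an ideal of the semisimple algebra $\QQ(v)\otimes\dH$. The form is
nonzero on the simple factor belonging to $E$, so $IE_v=0$. But $\dC_yE_v\ne0$ for some
$y\in c_E\cap\dW$. This proves (a).

Next we use the duality of \cite[\S3]{DM}, which extends that of \cite{DL2}; compare
\cite[2.19]{L4}. It is an isometry of the space of class functions on $G^F\s$. It takes $\tilde\rho$
to a multiple of an extension of the dual representation $\rho^*$. It takes $\dR_y$ to
$\sgn(yw_1)\dR_y$, where $\sgn$ is the sign character of the Coxeter group $\WW^\s$.

By 2.6(b), this character restricts to the sign character of $\dW$. So duality takes $\dR_E$ to
$\pm\dR_{E\otimes\sgn}$. For $\s=1$ this shows that $\rho^*\in\ce_{cw_0}$. Applying (a) to $\rho^*$
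and $E\otimes\sgn$ gives $cw_0\preceq c_Ew_0$, that is, $c_E\preceq c$. Hence $c=c_E$, and 2.3(ii) is
proved.

\sub{2.11} We prove 2.4. Fix $F$-stable $T\subset B$ in $G$. By Lang's theorem some $\s\in D^F$
normalizes both. It has finite order, dividing an even integer $m$. We identify $D^F$ with the coset
$G^F\s$ of $G^F\rtimes\ZZ/m$.

A Deligne--Lusztig character of $D^F$ is attached to the following: an $F$-stable maximal torus $T'$
and a Borel subgroup $B'\supset T'$, both normalized by some $\s'\in D^F$, and a $\s'$-fixed character
$\theta$ of $T'^F$. It is the alternating trace on the $\theta$-part of the cohomology of the
associated variety, and is defined up to a root of $1$.

Suppose first that the centre is connected. Then $G^F\to G_{\rm ad}^F$ is onto, so we can choose $\s$
to preserve an $F$-stable pinning. Write $(T',B')=g(T,B)g\inv$ with $g\inv F(g)=n_w$. Then
$w\in\WW^\s$ and $\s'\in T'^Fg\s g\inv$. The character $\theta$ corresponds to a $\s$-fixed $\la$ for
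which $w=yw_1$ with $y\in\dW$. Thus the Deligne--Lusztig characters are the $\dR_y$. The uniform
functions are therefore spanned by the $\dR_E$, and 2.4 follows from 2.3(ii).

In general let $G_1=(G\times T)/Z_G$ be the usual regular imbedding, and let $\pi:G_1\to S=G_1/G$ be
the projection. Put
$$\tilde G=\{(g,s_1,\dots,s_m)\in G_1\times S^m;\ \pi(g)=s_1\cdots s_m\}.$$
Let $F$ act on each coordinate, and let $\s$ send this element to
$(\s g,\s s_m,\s s_1,\dots,\s s_{m-1})$. Then $G\subset\tilde G$ is a regular imbedding, and
$\tilde G^F/G^F=(S^F)^m$ is an induced $\ZZ/m$-module. So $H^1(\ZZ/m,\cdot)$ vanishes on its character
group. Hence every $\theta$ as above extends to a $\s'$-fixed character of $\tilde T'^F$, where
$\tilde T'$ is the maximal torus of $\tilde G$ containing $T'$.

Passing from $G$ to $\tilde G$ in this way changes neither the Deligne--Lusztig variety in the flag
manifold nor its equivariant local system. Conversely, a pair $(\tilde T',\tilde B')$ normalized by an
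element of $\tilde G^F\s$ is normalized by an element of $G^F\s$, because
$\tilde G^F=\tilde T'^FG^F$. So the Deligne--Lusztig characters of $G^F\s$ are exactly the
restrictions of those of $\tilde G^F\s$. The uniform functions are thus spanned by the restrictions
of the $\dR_E$, and each of these is supported on one family. The families of $G^F$ are disjoint,
since the linear characters of $\tilde G^F/G^F$ permute the families of $\tilde G^F$. This proves 2.4.

\section*{3. The multiplicities}

\sub{3.1} Fix $c$ with $\dci_c\ne\emptyset$. Define a linear map $R:\CC\dci_c\to\CC^{M_c}$ by
$R(E)(x_\rho)=\langle\dR_E,\tilde\rho\rangle$ if $\rho$ is $\s$-stable, and $R(E)(x_\rho)=0$
otherwise. By 2.3(i) and (ii), $R$ preserves inner products. For $y\in c$ define a function on $M_c$
by
$$b_y=\Big|\sum_{E\in\ci_c}\e_E\tr(t_y\D,E_\infty)\hat x_E\Big|.$$
It depends only on $(W,\g)$, and $\|b_y\|=\|A_y\|$.

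For $\rho\in\ce_c$ put $V_{y,\rho}=\Hom_{G^F}(\rho,\HH^{|yw_1|+a(y)}(y))$. Take the coefficient of
$v^{a(y)}$ in 2.3(i), first for the identity automorphism and then for $\s$. By 1.2(a), 1.6 and
2.3(ii) we get
\begin{equation}
b_y(x_\rho)=\dim V_{y,\rho},\qquad R(\dA_y)(x_\rho)=\pm\tr(\s,V_{y,\rho}).\tag{a}
\end{equation}
In the second formula $y\in\dot c$, $\rho$ is $\s$-stable, and the sign depends only on $y$. It
follows that
\begin{equation}
|R(\dA_y)|\le b_y\qquad(y\in\dot c).\tag{b}
\end{equation}

Every datum comes from an adjoint group with $\la=1$. We write $R^1$ for the map $R$ of such a group,
taking $m=2$ if $\s^2=1$.

\sub{3.2} A {\it model} for $c$ consists of a subset $S\subset\dot c$, an injection
$\iota:\dci_c\to M_c$ whose image contains $(1,1)$, and signs $\dot\e_E$. We require that the
functions $R^0(E)=\dot\e_E\widehat{\iota(E)}$ be real, and that their linear extension $R^0$ satisfy
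the following.
\begin{enumerate}
\item The $\dA_y$ $(y\in S)$ span $\CC\dci_c$.
\item $|R^0(\dA_y)|=b_y$ for $y\in S$.
\item Call $y,z\in S$ {\it linked} if $R^0(\dA_y)R^0(\dA_z)$ is everywhere $\ge0$ or everywhere
$\le0$. Then for each $x\in M_c$ the set $S_x=\{y\in S;\,b_y(x)\ne0\}$ is connected under linking.
\end{enumerate}
This notion involves only the datum and the operators $\D$. We show:

(a) {\it If $c$ has a model, then the conclusion of {\rm 2.3(iii)} holds for $c$.}

Both $R$ and $R^0$ preserve inner products. By (2) and 3.1(b), we must have $|R(\dA_y)|=b_y$ for
$y\in S$. If $y,z$ are linked, then
$$\sum_xR(\dA_y)(x)\overline{R(\dA_z)(x)}=\sum_xR^0(\dA_y)(x)R^0(\dA_z)(x)=\pm\sum_xb_y(x)b_z(x).$$
This is the case of equality in the triangle inequality, so the first two sums agree term by term.
By (3), the ratio $u(x)=R(\dA_y)(x)/R^0(\dA_y)(x)$ is independent of $y\in S_x$.

The set $S_x$ is nonempty, by (1) and because $\widehat{(1,1)}$ has no zeros. Thus $R=uR^0$ with
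$|u|=1$, and every $\rho\in\ce_c$ is $\s$-stable. By 3.1(a), $\s$ acts as a scalar on $V_{y,\rho}$ for
$y\in S_{x_\rho}$. As $m$ is even, $u(x_\rho)$ is an $m$-th root of $1$. Replacing $\tilde\rho$ by
$u(x_\rho)\tilde\rho$ gives the required formula. The formula for $\iota(E)=(1,1)$ determines the
$\tilde\rho$. This proves (a).

It remains to construct a model for each datum which satisfies $(*)$.

\sub{3.3} A product of models is a model for the product of the data. For (3), note that $(y,z)$ and
$(y',z)$ are linked whenever $y$ and $y'$ are. By $(*)$ we may therefore assume that either all
components of $W$ have type $A$, or $\g$ permutes the components transitively and $\s$ preserves each
of them.

Suppose that all components have type $A$. Then $M_c$ is a point, so the existence of $R^1$ gives
$|\dci_c|=1$. The $t_y$ $(y\in c)$ are the matrix units for a basis which $\D$ permutes up to sign.
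Hence $b_y\le1$. Choose $y$ with $\dA_y\ne0$. Then $1\le\|\dA_y\|\le b_y\le1$, and $S=\{y\}$ gives a
model.

Suppose that $W=W_1\times\g(W_1)\times\dots\times\g^{k-1}(W_1)$ with $W_1$ irreducible and
$\s$-stable. Let $c_1$ be the factor of $c$ in $W_1$. The map $E_1\mapsto E_1^{\otimes k}$ identifies
the sets $\ci_{c_1},\dci_{c_1}$ of the datum $(W_1,\g^k,\s)$ with $\ci_c,\dci_c$. We may take for $\D$
the cyclic shift, followed by the operator $\D$ of $E_1$ on the first factor. For $y\in\dot c_1$ let
$d$ be the distinguished involution with $t_dt_y=t_y$, and put $y'=y\g(d)\cdots\g^{k-1}(d)$. Then
$$\tr(t_{y'}\D,(E_1^{\otimes k})_\infty)=\tr(t_d^{k-1}t_y\D,(E_1)_\infty),$$
and likewise in $\dJ$. So $b_{y'}=b_y$ and $\dA_{y'}=\pm\dA_y$. Hence a model for $c_1$ gives one for
$c$, and we may assume that $W$ is irreducible.

If $\s=1$, take $S=c$, $\iota(E)=x_E$ and $\dot\e_E=\e_E$. By 1.6 and 3.1(a) we have
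$R^0(A_y)(x_\rho)=\pm\e_\rho b_y(x_\rho)$, with a sign depending only on $y$. So all pairs are linked,
and we have a model.

\sub{3.4} We are left with $W$ irreducible of type $D$ or $E_6$, and $\s\ne1$. Then $\g$ is a power
of $\s$, so it is trivial on $\dW$. The group $\cg_c$ is $(\ZZ/2)^n$ with $n\ge0$, except for one cell
of $E_6$, where it is $S_3$.

All the simple $W$-modules belonging to $c$ are $\s$-stable. So are all the unipotent representations
in the family $c$ of the adjoint group. Indeed, the only ones moved by a graph automorphism form
families with one element \cite[Theorem 2.5]{Ma2}. Hence 3.1(a) gives:

(a) {\it If $y\in\dot c$ and $b_y\le1$, then $|R^1(\dA_y)|=b_y$.}

The modules $[d]$ are the constructible representations \cite{L2}. For the $W$-modules belonging to
$c$ we have $f_E\le|\cg_c|$. We shall use the following remark.

(b) {\it If $|\Om_d|=|\cg_c|$, then the $t_y$ $(y\in\Om_d)$ form a group.}

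Indeed, the ring $t_dJt_d$ has nonnegative structure constants. By the Perron--Frobenius theorem it
has a one-dimensional character which is positive on the basis. The values are integers, and by
1.3(a) the sum of their squares is at most $|\cg_c|$. So they all equal $1$. Thus a product of basis
elements is a basis element, and $t_yt_{y\inv}=t_d$. In this case we regard $\Om_d$ itself as a group.

\sub{3.5} Assume that $\cg_c=(\ZZ/2)^n$, and let $d\in\dot c$ be distinguished. The module $[d]$ is a
sum of $2^n$ distinct simple modules $E_1$. By 3.4(b), $\Om_d$ is an elementary abelian group of order
$2^n$. Its characters are the functions $\chi_{E_1}(y)=\tr(t_y,(E_1)_\infty)$. Define signs by
$\eta_{E_1}=\e_{E_1}\tr(t_d\D,(E_1)_\infty)$. For $y\in\Om_d$ we have
$$b_y(x)=2^{-n}\Big|\sum_{E_1\subset[d]}\eta_{E_1}\chi_{E_1}(y)(-1)^{(x,x_{E_1})}\Big|.$$
These numbers are integers, and $\sum_yb_y(x)^2=1$ by orthogonality. Therefore:

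(a) {\it For each $x\in M_c$ there is exactly one $y=y_d(x)\in\Om_d$ with $b_y(x)\ne0$. For this $y$
we have $b_y(x)=1$, and $\eta_{E_1}\chi_{E_1}(y)(-1)^{(x,x_{E_1})}$ is independent of
$E_1\subset[d]$.}

By 3.4(a), $\|\dA_y\|^2=\|b_y\|^2=2^n$ for $y\in\dot\Om_d$. On the other hand
$\|\dA_d\|^2=|\dot\Om_d|$ by 1.3. Hence $\dot\Om_d=\Om_d$. By 1.1(b), the $\dt_y$ $(y\in\Om_d)$
multiply as in the group $\Om_d$, up to sign. No two of them anticommute, since otherwise some
$\dA_y$ would be zero.

It follows that $[d]_\s$ is a sum of $2^n$ distinct simple modules $E$. The functions
$\chi_E(y)=\tr(\dt_y,E_\infty)$ take values $\pm1$, and any product $\chi_E\chi_{E'}$ is a character
of $\Om_d$. We have $E=2^{-n}\sum_{y\in\Om_d}\chi_E(y)\dA_y$. By (a) this gives
\begin{equation}
R^1(E)(x)=2^{-n}\chi_E(y)R^1(\dA_y)(x),\qquad y=y_d(x).\tag{b}
\end{equation}
In particular $|R^1(E)|=2^{-n}$ everywhere.

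Given $E,E'\subset[d]_\s$, choose $E_1,E'_1\subset[d]$ such that
\begin{equation}
\chi_E\chi_{E'}=\chi_{E_1}\chi_{E'_1}.\tag{c}
\end{equation}
By (a) and (b),
$$R^1(E)(x)/R^1(E')(x)=\eta_{E_1}\eta_{E'_1}(-1)^{(x,\,x_{E_1}+x_{E'_1})}.$$

Fix $E_0\in\dci_c$ and put $R^0(E)=2^{-n}R^1(E)/R^1(E_0)$. Follow a chain of left cells from $E_0$ to
$E$, as in 1.3. We find that $R^0(E)=\dot\e_E\widehat{\iota(E)}$ for a unique sign $\dot\e_E$ and a
unique $\iota(E)\in M_c$. They are determined by $\iota(E_0)=0$, $\dot\e_{E_0}=1$, and the rule that
(c) implies
\begin{equation}
\iota(E)+\iota(E')=x_{E_1}+x_{E'_1},\qquad\dot\e_E\dot\e_{E'}=\eta_{E_1}\eta_{E'_1}.\tag{d}
\end{equation}

The map $R^0$ is $R^1$ multiplied by a function of absolute value $1$. So $\iota$ is injective, and
(b) holds for $R^0$. Let $S$ be the union of the $\Om_d$ with $d\in\dot c$. Conditions (1) and (2) of
3.2 hold. If $[d]_\s$ and $[d']_\s$ share a constituent, then (b) shows that each element of $\Om_d$ is
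linked to each element of $\Om_{d'}$. The set $S_x$ has one element in each $\Om_d$, so (3) holds as
well. We have a model.

\sub{3.6} Assume that $\cg_c=S_3$. Then $W$ has type $E_6$, and $\dW$ has type $F_4$ with weights
$1,1,2,2$. We denote simple modules by their dimensions. The modules $[d]$ are
$$\mathbf{80}+\mathbf{90}+\mathbf{60},\qquad\mathbf{80}+\mathbf{10}+\mathbf{60},\qquad
\mathbf{80}+2\cdot\mathbf{90}+\mathbf{20}.$$
Here $\mathbf{80},\mathbf{90},\mathbf{10},\mathbf{60},\mathbf{20}$ have labels
$(1,1),(1,r),(g_3,1),(g_2,1),(1,\e)$ and $f_E=6,3,3,2,6$; see \cite[Ch.~4]{L1}. By \cite{Ge}, the
modules $[d]_\s$ are
$$\mathbf{12}+\mathbf6_1+\mathbf{16},\qquad\mathbf{12}+\mathbf6_2+\mathbf{16},\qquad
\mathbf4+\mathbf{16}.$$
The generic degrees give $f_E=6,3,3,2,2$ for
$\mathbf{12},\mathbf6_1,\mathbf6_2,\mathbf{16},\mathbf4$. Choose $d_1,d_2,d_3$ affording these three
modules, in this order. We need the following functions $\hat z$.
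$$\begin{array}{c|cccccccc}
z&(1,1)&(1,r)&(1,\e)&(g_2,1)&(g_2,\e)&(g_3,1)&(g_3,\theta)&(g_3,\theta^2)\\\hline
(1,1)&1/6&1/3&1/6&1/2&1/2&1/3&1/3&1/3\\
(1,r)&1/3&2/3&1/3&0&0&-1/3&-1/3&-1/3\\
(1,\e)&1/6&1/3&1/6&-1/2&-1/2&1/3&1/3&1/3\\
(g_2,1)&1/2&0&-1/2&1/2&-1/2&0&0&0\\
(g_2,\e)&1/2&0&-1/2&-1/2&1/2&0&0&0\\
(g_3,1)&1/3&-1/3&1/3&0&0&2/3&-1/3&-1/3
\end{array}$$

Let $d\in\dot c$. If $|\Om_d|=3$ then $\s$ is trivial on $\Om_d$, since it fixes the three characters
of $t_dJt_d$. If $|\Om_d|=6$ then $\Om_d\cong S_3$ by 3.4(b), and $\s$ has $2$ or $6$ fixed points on
it. Now $|\dot\Om_{d_j}|=3,3,2$ for $j=1,2,3$. Hence $|\Om_{d_1}|=|\Om_{d_2}|=3$, and $\s$ acts on
$\Om_{d_3}\cong S_3$ as conjugation by a transposition $\tau$.

Let $j\in\{1,2\}$. For both $J$ and $\dJ$, the character table on $\Om_{d_j}$ is an integer matrix. By
1.3(a) its rows are orthogonal, with square lengths $6,3,2$. Its column at $d_j$ is $\pm(1,1,1)$.
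These conditions force the other two columns to be $\pm(1,1,-1)$ and $\pm(2,-1,0)$. By 3.1(b) we have
$\|\dA_y\|\le\|A_y\|$, so the two rings have the same column, up to sign, at each $y$. Write
$\Om_{d_j}=\{d_j,d'_j,d''_j\}$ in this order.

Let $z_j\in\{(1,r),(g_3,1)\}$ be the label of the constituent of $[d_j]$ with $f_E=3$. Define the
signs $\eta_{E_1}$ as in 3.5, and call them $\eta^{(6)},\eta^{(3)},\eta^{(2)}$ according to the value
of $f_{E_1}$. The value of $b_{d_j}$ at $(1,1)$ is $|\eta^{(6)}/6+\eta^{(3)}/3+\eta^{(2)}/2|$. It is an
integer, so $\eta^{(3)}=\eta^{(6)}$. Put $\eta_j=\eta^{(2)}\eta^{(6)}$. Then
\begin{equation}
\begin{gathered}
b_{d_j}=\widehat{(1,1)}+\hat z_j+\eta_j\widehat{(g_2,1)},\qquad
b_{d'_j}=\widehat{(1,1)}+\hat z_j-\eta_j\widehat{(g_2,1)},\\
b_{d''_j}=2\widehat{(1,1)}-\hat z_j.
\end{gathered}\tag{a}
\end{equation}
No absolute values are needed: by the table, the right sides take only the values $0$ and $1$.

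Suppose that $z_1=z_2$. Then $R^1(\dA_{d''_1})$ and $R^1(\dA_{d''_2})$ are supported on the same five
points. Their values there are $\pm1$, since $m=2$. So their inner product is odd. But
$\langle\dA_{d''_1},\dA_{d''_2}\rangle=\pm4$. Hence $z_1\ne z_2$. Now 3.1(b) gives
$$2=|\langle\dA_{d_1},\dA_{d_2}\rangle|\le\langle b_{d_1},b_{d_2}\rangle=1+\eta_1\eta_2.$$
So $\eta_1=\eta_2$. Call this sign $\eta$; it is $1$ if $\g=1$.

We turn to $d_3$. If $\g=1$ put $u=\tau$ and $\kappa=1$. If $\g=\s$ put $u=d_3$ and $\kappa=-1$. In the
second case, Schur's lemma shows that $\D$ acts as $\pm t_\tau$ on each $t_{d_3}(E_1)_\infty$. So in
both cases $b_u=|\widehat{(1,1)}\pm\widehat{(1,\e)}|$. Integrality forces the minus sign. Thus $b_u$ is
the characteristic function of $\{(g_2,1),(g_2,\e)\}$. By 1.3(a) we also have
$\dA_u=\pm(\mathbf{16}-\kappa\,\mathbf4)$.

Define $\iota$ and the signs by
\begin{equation}
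R^0(\mathbf{12})=\widehat{(1,1)},\quad R^0(\mathbf6_j)=\hat z_j,\quad
R^0(\mathbf{16})=\eta\widehat{(g_2,1)},\quad R^0(\mathbf4)=\kappa\eta\widehat{(g_2,\e)}.\tag{b}
\end{equation}
Let $S=\Om_{d_1}\cup\Om_{d_2}\cup\{u\}$. Condition (1) of 3.2 holds. For $y\in S-\{u\}$ we have
$R^0(\dA_y)=\pm b_y$ by (a), so all these elements are linked to each other. The table gives
$|R^0(\dA_u)|=b_u$. The supports of $b_{d_1}$ and $b_{d'_1}$ each meet the support of $b_u$ in one
point, and together they cover it. So $u$ is linked to $d_1$ and to $d'_1$, and (3) holds. We have a
model. This completes the proof of Theorem 2.3.

\sub{3.7} We now make the rule 3.5(d) explicit. First let $W$ have type $D_4$, let $\s$ have order $3$
and let $n=1$. Then $\dci_c$ consists of the two modules of dimension $2$. Exactly two left cells of
$W$ afford $\mathbf8+\mathbf2$, so both are $\s$-stable. Hence the image of $\iota$ is
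$\{x_{\mathbf8},x_{\mathbf2}\}$.

Next let $W$ have type $E_6$ and let $n=1$. The modules $[d]$ are $\mathbf{30}+\mathbf{15}$ and
$\mathbf{30}+\mathbf{15}'$, where we choose the notation so that $\tr(w_0,\mathbf{15})=7$. By
\cite{Ge}, the modules $[d]_\s$ are $\mathbf1+\mathbf8$, $\mathbf8+\mathbf9$ and $\mathbf9+\mathbf2$.
They occur $1$, $7$ and $2$ times.

Since $\iota$ is injective, 3.5(d) shows that the seven cells of the middle kind have one of the two
modules $[d]$, and the remaining three have the other. Now $w_0$ permutes the lines
$t_d\mathbf{15}_\infty$ as $\s$ permutes the $d$, so it fixes at least seven of them. Taking
$E_0=\mathbf8$, we get
$$\iota(\mathbf8)=0,\quad\iota(\mathbf9)=x_{\mathbf{15}},\quad\iota(\mathbf1)=x_{\mathbf{15}'},\quad
\iota(\mathbf2)=x_{\mathbf{15}}+x_{\mathbf{15}'}.$$

\sub{3.8} Let $W$ have type $D$ and let $\s$ have order $2$. We use the symbols of \cite[4.6]{L1} and
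\cite[\S22]{L3}. They have defect $0$ for $W$ and defect $2$ for $\dW$. A $\s$-stable cell $c$
corresponds to a multiset of entries. Its set $Z$ of unrepeated entries has $2n+2$ elements.

The $W$-modules belonging to $c$ are the $E_N=E_{Z-N}$, where $N\subset Z$ and $|N|=n+1$. The
$\dW$-modules with the same multiset are the $\dE_P$, where $P\subset Z$ and $|P|=n+2$. Here $N$ and
$P$ list the unrepeated entries of the first row. The space $M_c$ consists of the even subsets of $Z$
modulo $Z$, under symmetric difference. Its form is $(x,z)=|x\cap z|\bmod2$, and
$x_{E_N}+x_{E_{N'}}=N+N'$. We show that the $\dE_P$ are the members of $\dci_c$, and that
\begin{equation}
\iota(\dE_P)+\iota(\dE_{P'})=P+P'.\tag{a}
\end{equation}

Tensoring with the sign character reflects and complements the symbols. It acts in the same way on
the multisets for $W$ and for $\dW$, and it preserves $N+N'$ and $P+P'$. So in proving (a) we may
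label the modules of $J$ and $\dJ$ by $E_\spadesuit$ instead of $E_\infty$.

Let $j$ be truncated induction from $S_k\times W'$ to $W$, with the sign character on $S_k$. Here $W'$
has type $D$ and rank at least $1$. Define $j$ from $S_k\times\dW'$ to $\dW$ likewise. In both cases
$j$ adds $1$ to the $k$ largest entries. If this separates two equal entries, the result is the sum
of the two possible symbols.

Every multiset with $Z\ne\emptyset$ arises from $\{0,1\}$ by these operations and by tensoring with
sign. Indeed, a gap in the entries can be closed. If neither the multiset nor its sign twist has a
gap, it is $\{0,1,\dots,2n+1\}$ up to shift, and for $n\ge1$ its last entry can be lowered. It
follows by induction that $c$ and $\dot c$ have the same multiset.

Multiplication by the longest element of $S_k$ takes a distinguished involution $d_0\in\dW'$ to a
distinguished involution $d$, and imbeds $\Om_{d_0}$ in $\Om_d$ as a subgroup. Comparing leading
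coefficients of characters gives $[d]=j[d_0]$ and $[d]_\s=j[d_0]_\s$. It also shows that $\chi_E$
restricts to $\chi_{E'}$ if $E$ occurs in $jE'$. Below, $j$ denotes any composite of such steps.

Suppose first that $P'=P+\{z,z'\}$, where $z<z'$ and no entry lies between $z$ and $z'$. Lower all
entries $\ge z'$ by $z'-z$. This gives a module $\dE'$ with $j\dE'=\dE_P+\dE_{P'}$. Choose $d_0$ with
$\dE'\subset[d_0]_\s$, and choose $E'\subset[d_0]$. Then $jE'=E_N+E_{N'}$ with $N+N'=\{z,z'\}$. The
characters $\chi_{\dE_P}\chi_{\dE_{P'}}$ and $\chi_{E_N}\chi_{E_{N'}}$ of $\Om_d$ are nontrivial, and
both are trivial on the subgroup $\Om_{d_0}$ of index $2$. So they are equal, and 3.5(d) gives (a)
for this pair. If no repeated entry lies between two elements of $Z$, such moves connect all the
$P$. Then (a) holds for all $P,P'$.

Now take an arbitrary cell, with set of unrepeated entries $Z_0$. Apply steps $j$ which separate the
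repeated entries lying between elements of $Z_0$. We reach a cell of the kind just treated. Its set
$Z$ consists of a copy of $Z_0$ and some new pairs. Let $K$ contain one element of each new pair.

If $\dE_P,\dE_{P'}\subset[d_0]_\s$, then $\dE_{P\cup K},\dE_{P'\cup K}\subset[d]_\s$. Choose
$E_N,E_{N'}\subset[d]$ for the latter two as in 3.5(c). By the case already proved, $N+N'=P+P'$ modulo
$Z$. Restricting to $\Om_{d_0}$, we see that $E_{N\cap Z_0},E_{N'\cap Z_0}$ satisfy 3.5(c) for
$\dE_P,\dE_{P'}$. This gives (a) for two modules in a common left cell. The general case follows by
the chains of 1.3.

In particular, let $G$ and $\la$ be as in 2.1, with $W$ of type $D$ and $\s$ of order $2$ on $W$. Fix
$P_0$ and take $E_0=\dE_{P_0}$. Then
\begin{equation}
\dR_{\dE_P}=\dot\e_{\dE_P}\,2^{-n}\sum_{\rho\in\ce_c}(-1)^{|x_\rho\cap(P+P_0)|}\tilde\rho.\tag{b}
\end{equation}
The signs $\dot\e_{\dE_P}$ are given by 3.5(d), and are all $1$ if $\g=1$. For $\la=1$ and $P=P_0$ this
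is the formula announced in \cite[2.21]{L4}.

\sub{3.9} Finally we show that $(*)$ cannot be removed from 2.3(iii). Let $G_1$ be split adjoint of
type $B_2$, with Frobenius map $F_1$. Take $G=G_1\times G_1$, $F(g,h)=(F_1h,F_1g)$, $\s(g,h)=(h,g)$ and
$\la=1$. Let $c=c_1\times c_1$, where $c_1$ is the middle cell of $B_2$. Let $d\in c_1$ be
distinguished.

For both $z\in\Om_d$ we have $t_z^2=t_d$, hence $b_{(z,z)}=b_{(d,d)}$. This function is supported on
two points. Each $E\subset[(d,d)]_\s$ is a linear combination of the two vectors $\dA_{(z,z)}$. So by
3.1(b), $\dR_E$ has at most two constituents. A column of the Fourier matrix of $M_c$ has four
nonzero entries. When $(*)$ fails, 2.3(i), 2.3(ii) and 2.4 still hold, but we do not determine the
multiplicities.

\end{document}
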